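\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title[Type I ancient Ricci flows]{Type I ancient Ricci flows with
nonnegative curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete Type I ancient Ricci flows with nonnegative
curvature operator, in every dimension and with no noncollapsing
assumption. The universal cover of such a flow is a product of a
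Euclidean space, shrinking compact symmetric spaces, and members of an
$m$-parameter family of collapsed flows on $S^{2m+1}$, which we
construct. In particular, all three-dimensional Type I ancient Ricci
flows are determined up to coverings.
\end{abstract}
\maketitle

\section{Introduction}

Ancient solutions were introduced by R.~Hamilton \cite{H95} as models
for the singularities of the Ricci flow. In dimension three the
noncollapsed ones have been classified by S.~Brendle \cite{Br} and by
S.~Brendle, P.~Daskalopoulos and N.~Sesum \cite{BDS}. Much less is known
about collapsed solutions. The subject of this paper is the class of
complete solutions $(M^n,g(t))$ of
\begin{equation}\label{rf}
\frac{\partial g}{\partial t}=-2Rc,\qquad |Rm|\le \frac{C}{|t|},
\qquad t\in(-\infty,-1],
\end{equation}
which are called Type I ancient solutions.

B.~Chow, P.~Lu and L.~Ni \cite[Problem 9.41]{CLN} asked whether a nonflat
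solution of (\ref{rf}) with nonnegative curvature operator,
$$Rm\ge 0,$$
has to be $\kappa$-noncollapsed. If it is, then it is locally symmetric.
This was proved by L.~Ni \cite{Ni} for closed solutions, and by S.~Lynch
and A.~Royo Abrego \cite{LR} in general. However, V.~A.~Fateev \cite{Fa}
and I.~Bakas, S.~Kong and L.~Ni \cite{BKN} found on each sphere
$S^{2m+1}$ a collapsed solution of (\ref{rf}) with $Rm>0$, consisting of
Berger metrics. For related solutions on torus bundles, see \cite{LW}.
Later L.~Cheng and Y.~Zhang \cite{CZ} proved that a solution of
(\ref{rf}) with positive sectional curvature is noncollapsed if $M$ is
noncompact or $n$ is even, and they classified the noncompact solutions
in dimension three.

Each of these rigidity results rests on an injectivity radius bound,
which is either assumed or deduced from the theorems of Gromoll--Meyer and
Klingenberg. On odd-dimensional spheres this bound fails, and the
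classification has remained open, even on $S^3$. We complete it here.
For $w=(w_0,\dots,w_m)\in(0,\infty)^{m+1}$, let $\xi_w$ be the vector
field on $S^{2m+1}\subset\C^{m+1}$ which generates the flow
$z_j\mapsto e^{\sqrt{-1}w_j\tau}z_j$.

\begin{thm}\label{main}
(1) For every $m\ge1$ and $w\in(0,\infty)^{m+1}$ there is a collapsed
Type I ancient solution $g_w(t)$ on $S^{2m+1}$ with $Rm>0$, which is
invariant under the standard torus $T^{m+1}$. As $t\to-\infty$, the length
of $\xi_w$ tends to a positive constant, and the metric induced by
$|t|^{-1}g_w(t)$ transversally to $\xi_w$ converges modulo diffeomorphisms
to the Sasaki--Ricci soliton with weights $w$. The solutions $g_w$ and
$g_{w'}$ agree up to isometry, parabolic rescaling and time translation
if and only if $w$ and $w'$ agree up to order and a common factor.

(2) Every complete simply connected Type I ancient solution with
$Rm\ge0$ is a Riemannian product, each factor of which is a Euclidean
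space, a shrinking compact irreducible symmetric space, or one of the
$g_w$ up to parabolic rescaling and time translation.
\end{thm}

Complete three-dimensional ancient solutions have $Rm\geq0$ by a theorem
of B.~L.~Chen \cite{Ch}. So no sign condition is needed in this dimension.

\begin{cor}
The universal cover of a complete three-dimensional Type I ancient
solution is $\R^3$, the shrinking round $S^2\times\R$ or $S^3$, or, up to
rescaling and time translation, $g_{(1,a)}$ for exactly one
$a\in[1,\infty)$.
\end{cor}

\begin{rem}
Equal weights give the solutions of \cite{Fa,BKN}. The other $g_w$ appear
to be new. Our starting point is the method by which L.~Ma and L.~Cheng
\cite{MC} proved a Myers-type theorem with the Yamabe flow. Following
K.~Fukaya \cite{Fu} and D.~Glickenstein \cite{Gl}, they take limits of
dilations without an injectivity radius bound and apply the strong maximum
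principle to the local limits. They then use a canonical vector field of
the limit to recover the missing bound. In our case the vector field is a
null direction of the Ricci tensor. We show that it comes from an exact
Killing field, and we recover an injectivity radius bound after
stretching the metric along this field. We also use the stable collapse
of 2-connected manifolds, which was discovered by A.~Petrunin, X.~Rong and
W.~Tuschmann \cite{PT,PRT}.
\end{rem}

\section{Preliminaries}

For a solution of (\ref{rf}), Shi's estimates give
$|\nabla^jRm|\le C_j|t|^{-1-j/2}$. If $M$ is closed, Hamilton's distance
distortion estimate \cite[\S17]{H95} gives
$\operatorname{diam}g(t)\le C\sqrt{|t|}$. Solutions with bounded curvature
are unique forward and backward in time. Their isometry groups and
restricted holonomy groups do not depend on $t$ \cite{K1,K2}.

Let $t_i\to-\infty$, and pull the flows $|t_i|^{-1}g(|t_i|t)$ back to balls
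of a fixed small radius by exponential maps at time $-1$. A subsequence
converges smoothly to a Ricci flow on a ball (see \cite{Gl} and
\cite[\S2]{MC}). We call its slice at time $-1$ a \emph{local limit}. If
$Rm\ge0$, the image of $Rm$ is a parallel subbundle on every local limit.
This is Hamilton's strong maximum principle \cite{H86}, which does not
require completeness.

We need the following form of the theory of collapse. The torus action
and the invariant metrics are constructed in \cite{Fu} and
\cite[\S\S2--4, 7]{CFG}. For the simply connected case and the equivariant
identification of the bases, see \cite{PT} and \cite[\S3]{Ro}.

\begin{thm}\label{cfg}
Let $g_i$ be metrics on a closed simply connected manifold $M^n$ with
uniformly bounded diameter, $|\nabla^jRm|\le C_j$ for all $j\geq0$, and
$\vol(g_i)\to0$. After passing to a subsequence, a torus $\T$ of positive
dimension acts freely on their oriented orthonormal frame bundles $P_i$,
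commuting with $SO(n)$. There are $SO(n)\times\T$-invariant metrics on
$P_i$ such that:

(1) their differences from the canonical metrics tend to zero with all
covariant derivatives;

(2) the action fields $X$ of $\T$ satisfy $|\nabla^jX|\le C_j'|X|$;

(3) the quotients $P_i/\T$ can be identified with one closed
$SO(n)$-manifold $B$, on which the quotient metrics converge smoothly to a
Riemannian metric.
\end{thm}

From now until Section 6, $M$ is diffeomorphic to $S^n$, $n=2m+1\ge3$. By
Borel's formula \cite[Ch.~XIII]{Bo}, every torus action on $M$ has an orbit
of dimension at most one.

An \emph{isometric flow} is a nowhere vanishing vector field $\xi$ which is
Killing for some metric. A \emph{basic} tensor is a $\xi$-invariant tensor
of the bundle $\nu=TM/\R\xi$. A \emph{transverse metric} $h$ is a basic
metric on $\nu$, and a \emph{connection} is an invariant $1$-form $\eta$
with $\eta(\xi)=1$. Derivatives and curvatures of $h$ are computed on local
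transversals, and integrals are taken against $\eta\wedge d\vol_h$.
Integration by parts, Schauder theory and Hodge theory hold for basic
tensors as on a closed manifold, including Hodge theory in the K\"ahler
case \cite{EK}. The Gysin sequence (see \cite[\S7.2]{BG}) gives the basic
cohomology ring
\begin{equation}\label{gysin}
H_B^*=\R[\epsilon]/(\epsilon^{m+1}),\qquad \epsilon=[d\eta].
\end{equation}

Suppose that $h$ is K\"ahler with K\"ahler form $\omega$. By (\ref{gysin}),
a constant multiple of $\xi$ has a connection with $d\eta=2\omega$, so that
$h+\eta^2$ is Sasakian. O'Neill's formulae give
\begin{equation}\label{berger}
Rm(h+\ell^2\eta^2)=Rm(h)+\ell^2(I-Rm_{FS})
\end{equation}
for constant $\ell>0$. Here $I$ is the identity of $\Lambda^2TM$, and
$Rm_{FS}$ is the curvature operator of constant holomorphic sectional
curvature $4$ on $\nu$. (The coefficient of $\ell^2$ is universal, and it
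can be read off from the Hopf fibration.) We call $h$ \emph{positive} if it
is K\"ahler and $Rm(h)>0$ on $\Lambda^{1,1}$. Then $h$ has positive sectional
curvature, and (\ref{berger}) is positive definite for small $\ell$.

\begin{lem}\label{hol}
If $h$ is a transverse metric on $M$ such that $Rm(h)\ge0$ and the image of
$Rm(h)$ is parallel, then $h$ is positive.
\end{lem}
\begin{proof}
By Bochner's formula the harmonic basic forms are the parallel ones. By
(\ref{gysin}), there is no nonzero parallel $1$-form, and the parallel
$2$-forms are the multiples of one nondegenerate form $\omega$. The holonomy
group of $\nu$ is connected and has no fixed vector. By the Bianchi identity
it is a product of groups acting on the separate irreducible summands. So
$\omega$ is the sum of its restrictions to these summands, and these are
parallel and nonzero. Hence $\nu$ is irreducible and $h$ is K\"ahler.

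By the Ambrose--Singer theorem, the image of $Rm(h)$ is the holonomy algebra
both of $\nu$ and of each local transversal. Since $h$ is not Ricci flat,
Berger's theorem shows that this algebra is $\mathfrak u(m)$, as claimed,
unless $h$ is locally symmetric. In that case the developing map is a circle
bundle from $M$ onto a simply connected compact irreducible Hermitian
symmetric space. By the Gysin sequence this space has the integral cohomology
ring of $\C P^m$. So it is $\C P^m$, and $h$ is again positive.
\end{proof}

\begin{lem}\label{conj}
Let $\gamma_i\to\gamma$ be smoothly convergent metrics on $M$, with Killing
fields $\xi_i\to\xi_\infty$, where $\xi_\infty$ has no zero. Suppose that each
$\xi_i$ is conjugate by a diffeomorphism to a constant multiple of one isometric
flow $\xi$. Then, along a subsequence, $\psi_i^*(c_i\xi_i)=\xi_\infty$ for some
constants $c_i\to1$ and diffeomorphisms $\psi_i$ tending smoothly to the identity.
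\end{lem}
\begin{proof}
By Ebin's slice theorem \cite{Eb} we may assume that the $\xi_i$ are Killing for
$\gamma$. After conjugation by isometries tending to the identity, a subsequence
lies, together with $\xi_\infty$, in the Lie algebra of one torus of isometries.
This torus has a one-dimensional orbit $O$. Rescale $\xi_i$ so that
$\xi_i=\xi_\infty$ on $O$, and let $\tau$ be the least period of $O$.

The closure of the flow of $\xi$ is a torus with finitely many isotropy groups and
slice representations. Hence the eigenvalues of the differential of
$\exp(\tau\xi_i)$ at a point $x\in O$ lie in a finite set independent of $i$. These
isometries fix $x$, commute, and converge to $\exp(\tau\xi_\infty)$. So they equal
$\exp(\tau\xi_\infty)$ for large $i$, and then $\xi_i=\xi_\infty$.
\end{proof}

A \emph{Sasaki--Ricci soliton} on $M$ is a transverse K\"ahler metric satisfying
$Rc+\nabla^2f=\frac12h$ for a basic function $f$. We give $(S^{2m+1},\xi_w)$ the
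transverse complex structure induced from $\C^{m+1}\setminus\{0\}$. The following
facts are known.

\begin{thm}\label{sol}
(1) \cite{He,HS} The normalized transverse Ricci flow of a Sasakian metric on $M$
with positive transverse bisectional curvature subconverges smoothly, modulo
diffeomorphisms, to a Sasaki--Ricci soliton. The Reeb field and the transverse
complex structure of the limit are isomorphic to those of some $(S^{2m+1},\xi_w)$.

(2) \cite{FOW,HS} Each $(S^{2m+1},\xi_w)$ carries a $T^{m+1}$-invariant
Sasaki--Ricci soliton $h_w$, and it deforms continuously to solitons for all nearby
weights.

(3) Every Sasaki--Ricci soliton on $(S^{2m+1},\xi_w)$ is isomorphic to $h_w$.
\end{thm}

Part (3) is the Sasakian case of the uniqueness theorem of G.~Tian and X.~Zhu
\cite{TZ}. Indeed, by the structure theorem for holomorphic fields on a soliton
\cite{TZ,Pet}, a soliton is invariant under a maximal torus of automorphisms, which
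we may take to be $T^{m+1}$. Its potential then solves a real Monge--Amp\`ere equation
on $\R^m$ whose gradient image is a given simplex. The solution is unique up to
translations \cite[Theorem 1.1]{BB}, and these are induced by the complexified torus.

\begin{lem}\label{pos}
Every $h_w$ is positive.
\end{lem}
\begin{proof}
By Theorem \ref{sol}, the least eigenvalue of $Rm(h_w)$ on $\Lambda^{1,1}$, minimized
over $M$, is continuous in $w$. It is positive for equal weights. If it were zero for
some $w$, we could apply the strong maximum principle to the transverse Ricci flow
generated by $h_w$, and this would contradict Lemma \ref{hol}.
\end{proof}

\section{Backward limits of collapsed solutions}

In this section and the next, $g(t)$ solves (\ref{rf}) on $M$ and satisfies
\begin{equation}\label{coll}
Rm\ge0,\qquad \lim_{t\to-\infty}|t|^{-n/2}\vol(g(t))=0 .
\end{equation}

\begin{thm}\label{limit}
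Let $t_i\to-\infty$ and $g_i=|t_i|^{-1}g(t_i)$. After passing to a subsequence, there
is an isometric flow on $M$ with a positive transverse metric $h$ such that all local
limits of $g_i$ are locally isometric to $\R\times h$. The averages of $R$, $R^2$ and
$|Rc|^2$ for $g_i$ converge to those for $h$.
\end{thm}
\begin{proof}
We first fix the torus action, as in \cite{PT}. Apply Theorem \ref{cfg} and replace
$P_i$ by its double cover, the spin bundle, which is $2$-connected. After passing to a
double cover of $\T$ or of $B$, all the conclusions hold with $G=Spin(n)$ in place of
$SO(n)$. The induced $\T$-invariant metrics $g_i'$ on $M=P_i/G$ satisfy $g_i'-g_i\to0$
with all covariant derivatives.

By the homotopy sequence, $B$ is simply connected and the Chern class identifies the
Lie algebra $\ft$ of $\T$ with $H_2(B;\R)$, and its integer lattice with
$H_2(B;\mathbb Z)$. Fix a Euclidean norm $|\cdot|$ on this space. Let $\|X\|_i$ be the
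length of the action field of $X\in\ft$ at a point of $P_i$. By Theorem \ref{cfg}(2),
different points give uniformly equivalent norms. Moreover, the fibre metric and the
curvature $\Omega_i$ of the orthogonal connection $\theta_i$ of $P_i\to B$ are bounded in
$C^\infty(B)$ when measured with $\|\cdot\|_i$. Since $\int_X\Omega_i=X$ for
$X\in H_2(B;\R)$, we get
$$\|\cdot\|_i\le C|\cdot|.$$

Let $\Omega$ be the harmonic representative of $[\Omega_i]$ for the limit metric on $B$.
It does not depend on $i$. We have $\Omega_i=\Omega+d\beta_i$, where $\beta_i$ is
$G$-invariant and bounded in $C^\infty(B)$ with respect to $\|\cdot\|_i$. The connections
$\theta_i-\beta_i$ all have curvature $\Omega$, so they are isomorphic. The isomorphisms
are $G$-equivariant. Indeed, the vertical part of the field generated by $[a,a']$, for
$a,a'\in\mathfrak g$, is determined by $\Omega(a,a')$, and
$\mathfrak g=[\mathfrak g,\mathfrak g]$. So, after diffeomorphisms, we have one
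$G\times\T$-manifold $P$, one action of $\T$ on $M$, and $\theta_i=\theta+\beta_i$ with
$\theta$ fixed.

We may assume that $\|\cdot\|_i$ converges to a seminorm. Its kernel $V$ is nonzero,
because the volume of $(\T,\|\cdot\|_i)$ is comparable to $\vol(g_i)$. Suppose that
$X\in V$ vanishes at a point of $M$. Then at a point of $P$ it equals the field of some
$a\in\mathfrak g$, and $|a|\le C\|X\|_i\to0$. Thus $a=0$ and $X=0$. Since $\T$ has an
orbit of dimension at most one in $M$, it follows that $V$ is a line, spanned by an
isometric flow $\xi_\infty$.

Choose convergent $|\cdot|$-orthonormal bases of $\ft$ which diagonalize $\|\cdot\|_i$,
with first vector $\xi_i\to\xi_\infty$. Then $\sigma_i=\|\xi_i\|_i\to0$, while the other
basis vectors have norms bounded away from zero. Let $\theta^1,\dots,\theta^p$ be the
components of $\theta$ in this basis. Consider the coframe consisting of
$\sigma_i\theta^1,\theta^2,\dots,\theta^p$ and a local coframe of $B$. In it, the $i$-th
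metric on $P$ is uniformly positive definite and has $C^\infty$-bounded coefficients.

Choose smoothly convergent $\T$-invariant connections $\eta_i$ for $\xi_i$ on $M$. A
$1$-form on $M$ which annihilates $\xi_i$ pulls back to a form without
$\theta^1$-component, and $\eta_i$ pulls back to $\theta^1$ plus such a form. Hence the
dual metric of $g_i'$ is uniformly positive definite and $C^\infty$-bounded in the coframe
given by $\sigma_i\eta_i$ and the differentials of transverse coordinates. In other words,
$$g_i'=h_i+\varphi_i^2(\sigma_i\eta_i+b_i)^2,$$
where $h_i,\varphi_i,b_i$ are basic for $\xi_i$ and subconverge smoothly to $h_\infty>0$,
$\varphi>0$ and $b$. If $\Sigma$ is a small transversal, the pullbacks of $g_i'$ by the
local diffeomorphisms
$$\Sigma\times\R\to M,\qquad (x,z)\mapsto\exp(z\xi_i/\sigma_i)x,$$
converge smoothly to
$$\hat g=h_\infty+\varphi^2(dz+b)^2 .$$
So $\hat g$ describes all local limits. In particular $Rm(\hat g)$ is nonnegative and has
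parallel image.

Now regard $\hat g$ as a transverse metric for $\xi_\infty$ on $M\times(\R/\mathbb Z)$. The
harmonic representative of $[dz]$ is $dz+du$, where $u$ is a basic function on $M$, and it
is parallel by Bochner's formula. Thus $\hat g$ is locally the product of a line and the
transverse metric $h$ induced on the graph $\{z=-u\}\cong M$. By Lemma \ref{hol}, $h$ is
positive. Finally, $d\vol_h$ is a constant multiple of $\varphi\,d\vol_{h_\infty}$. So the
normalized volume measures of $g_i$ converge to that of $h$, which proves the last claim.
\end{proof}

\begin{lem}\label{rate}
For $t\ll0$ the least eigenvalue of $Rc$ is simple. Let $e$ be a corresponding unit
eigenvector field. Then, uniformly on $M$ as $t\to-\infty$,
$$|Rc(e)|+|\partial_te|=o(|t|^{-1}),\qquad |\nabla e|=o(|t|^{-1/2}),$$
and the planes orthogonal to $e$ have curvature at least $c/|t|$ for some $c>0$. Moreover,
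$\vol(g(t))=|t|^{m+o(1)}$.
\end{lem}
\begin{proof}
Theorem \ref{limit} applies to every sequence of times, and it gives the statements about
$e$. For $\partial_te$, differentiate the eigenvector equation, and use that
$\partial_tRc=\Delta_LRc$ annihilates the $\R$-direction of a product $\R\times h$.

Let $r(t)$ be the average of $R$. By Theorem \ref{limit}, $r\ge c/|t|$. The derivative $r'$
is $r^2$ minus the average of $R^2-2|Rc|^2$. For the limit $h$, the Ricci form $\rho$ is
cohomologous to a multiple of $\omega$ by (\ref{gysin}). Integrating
$\rho^2\wedge\omega^{m-2}$ shows that the average of $R^2-2|Rc|^2$ for $h$ is $1-\frac1m$
times the square of the average of $R$. This also holds, trivially, when $m=1$. Hence
$r'=(\frac1m+o(1))r^2$, and $r=(m+o(1))/|t|$. Since $(\log\vol)'=-r$, the lemma follows.
\end{proof}

\section{A Killing field in the collapsing direction}

By a Killing field we mean a time-independent field which is Killing for all $g(t)$. We put
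$N_X(t)=\max_M|X|_{g(t)}$. This is nonincreasing in $t$.

\begin{lem}\label{short}
There are $\beta>0$, $c>0$, times $t_i\to-\infty$ and Killing fields $X_i$ such that
$N_{X_i}(t_i)\le C|t_i|^{\frac12-\beta}$ and $N_{X_i}(-1)\ge c$.
\end{lem}
\begin{proof}
We use the notation of the proof of Theorem \ref{limit}. By Lemma \ref{rate}, the volume of
$(\T,\|\cdot\|_i)$ is $|t_i|^{-1/2+o(1)}$. Minkowski's theorem gives a nonzero lattice vector
$Y_i$ with $\|Y_i\|_i\le|t_i|^{-\beta}$, where $\beta=1/(3p)$. Its flow $\phi_\tau$ on $M$ has
period one and preserves $g_i'$. This flow is nontrivial, since $G$ has no short closed
one-parameter subgroups. By Newman's theorem \cite[III.9]{Bre}, a nontrivial circle action on
$(M,g(-1))$ has an orbit of diameter at least a fixed constant. Hence
$\max|Y_i|_{g(-1)}\ge2c>0$.

All covariant derivatives of $Y_i$ with respect to $g_i'$ are $O(|t_i|^{-\beta})$. So the
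$j$-th derivative of $\tau\mapsto\phi_\tau^*g_i$ has norm at most $C_j|t_i|^{-j\beta}$. The
first derivative of a function of period one is bounded by the supremum of any higher
derivative. Therefore $|\Lie_{Y_i}g_i|=O(|t_i|^{-\infty})$, meaning that it is
$O(|t_i|^{-j})$ for all $j$. By interpolation the same is true of $|\nabla\Lie_{Y_i}g_i|$.

Following \cite{Br}, solve $\partial_tY=\Delta Y+Rc(Y)$ on $[t_i,-1]$ with $Y(t_i)=Y_i$. Then
$H=\Lie_Yg$ satisfies
$$\partial_tH=\Delta_LH,\qquad \partial_tY=\operatorname{div}H-\tfrac12\nabla\tr H .$$
By the Type I bounds and the maximum principle, $\max(|H|^2+|\nabla H|^2)$ grows on $[t_i,-1]$
by a factor of at most $|t_i|^C$. The metrics $g(t)$ on this interval are also equivalent up to
a factor $|t_i|^C$. So $H$, $\nabla H$ and $Y(-1)-Y_i$ are $O(|t_i|^{-\infty})$ for each of these
metrics. Let $X_i$ be the $L^2$ projection of $Y(-1)$ onto the Killing fields of $g(-1)$. The
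elliptic estimate on the fixed manifold $(M,g(-1))$ gives
$\max|Y(-1)-X_i|\le C\|H(-1)\|_{C^1}$. Thus $X_i-Y_i=O(|t_i|^{-\infty})$, and both bounds follow.
\end{proof}

The fields $X_i$ might be almost orthogonal to $e$ at time $t_i$. The next lemma will show that
they cannot stay so. A Killing field $X$ preserves $e$, and therefore $\nabla_eX=\nabla_Xe$. By
Lemma \ref{rate}, the skew-symmetry of $\nabla X$ and the diameter bound,
\begin{equation}\label{osc}
\sqrt{|t|}\,|\nabla_eX|+\operatorname{osc}_M g(X,e)=o(1)N_X(t),
\end{equation}
uniformly in $X$.

\begin{lem}\label{transv}
For every $\beta>0$ there are $K>1$, $\delta>0$ and $t_0<0$ with the following property. If
$t\le t_0$, and a Killing field $X$ satisfies $\min_M|g(X,e)|\le\delta N_X$ at time $Kt$, then
$$N_X(t)\le K^{(\beta-1)/2}N_X(Kt).$$
\end{lem}
\begin{proof}
Fix $K$, and suppose that there are counterexamples with $\delta\to0$ and $t\to-\infty$. Rescale
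so that $Kt$ becomes $-1$, and normalize $N_X(-1)=1$. At time $-1$ we have $|\nabla X|\le C$, and
(\ref{osc}) gives $g(X,e)\to0$ and $\nabla_eX\to0$.

Let $x$ be a minimum point of $|X|$ at this time. We claim that $|X|(x)\to0$, by Berger's argument
for zeros of Killing fields. We have $\nabla_XX=0$ at $x$. If the claim fails, a limit of the skew
maps $\nabla X(x)$ annihilates the nonzero orthogonal vectors $X$ and $e$. As $n$ is odd, it also
annihilates a unit vector $y$ orthogonal to both. Then
$$\tfrac12\nabla^2|X|^2(y,y)=|\nabla_yX|^2-Rm(X,y,X,y)$$
is negative in the limit by Lemma \ref{rate}. This is impossible at a minimum.

At $x$, the time derivative of the endomorphism $\nabla X$ has the form $\nabla Rc*X$, so it tends
to zero on $[-1,-1/K]$. Since $|\nabla X|^2=-\tr(\nabla X\circ\nabla X)$, we still have
$|\nabla X|(x)\le C+o(1)$ at time $-1/K$. At this time the curvature is at most $CK$ and the
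diameter is at most $CK^{-1/2}$. The Jacobi equation for $X$ along geodesics from $x$ now gives
$$N_X(-1/K)\le C\big(|X|(x)+K^{-1/2}|\nabla X|(x)\big)\le C'K^{-1/2}+o(1),$$
with $C'$ independent of $K$. This is a contradiction if $K^{\beta/2}>C'$.
\end{proof}

\begin{thm}\label{killing}
There is a nowhere vanishing Killing field $\xi$ such that, for a suitable sign of $e$,
$\xi/N_\xi(t)-e\to0$ uniformly as $t\to-\infty$. Moreover
$|t|^{j/2}|\nabla^j\xi|/N_\xi(t)\to0$ for all $j\ge1$.
\end{thm}
\begin{proof}
Take $X_i$ and $\beta$ from Lemma \ref{short}, and fix $\bar t\le t_0$. Suppose that the hypothesis
of Lemma \ref{transv} holds for $X_i$ at all the times $K^{-j}t_i\le\bar t$, $j\geq0$. At the last
of them we get
$$N_{X_i}\le C(\bar t)|t_i|^{(\beta-1)/2}|t_i|^{\frac12-\beta}=C(\bar t)|t_i|^{-\beta/2}.$$
For large $i$ this contradicts $N_{X_i}\ge c$. Since $\bar t$ is arbitrary, there are times
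$t_i'\to-\infty$ at which $|g(X_i,e)|>\delta N_{X_i}$ on all of $M$.

For a fixed nonzero tangent vector $X$, let $\psi(t)=g(X,e)^2/|X|^2$. By Lemma \ref{rate},
$$|t|\psi'\ge c\,\psi(1-\psi)-o(1),$$
uniformly in $X$. For the values of $X_i$ we have $\psi(t_i')\ge\delta^2$. By ODE comparison, there
is a function $\varepsilon(t)$, tending to $0$ as $t\to-\infty$, such that for each $t\ll0$ and all
large $i$,
$$g(X_i,e)^2\ge(1-\varepsilon(t))|X_i|^2\quad\text{on }M\times\{t\}.$$
Normalize the $X_i$ in the finite-dimensional space of Killing fields, and let $\xi\ne0$ be a limit.
It satisfies the same inequality for all $t\ll0$. Together with (\ref{osc}), this proves the first
claim. The scaled derivatives of $\xi/N_\xi$ and of $e$ are bounded, so the second claim follows from
Lemma \ref{rate} by interpolation.
\end{proof}

\section{Decay estimates}

Fix $w$. Let $\bar h=h_w$, with potential $f$, K\"ahler form $\omega$ and Ricci form $\rho$. We write
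$\Delta_f=\Delta-\nabla_{\nabla f}$ and $\delta_f=\delta+\iota_{\nabla f}$, and orthogonality refers
to the weight $e^{-f}$. The soliton identities give $\delta_f\rho=0$. By (\ref{gysin}), a multiple
$\xi$ of $\xi_w$ has a connection $\theta$ with $d\theta=\rho$. Every $\xi$-invariant metric can be
written uniquely as
\begin{equation}\label{ansatz}
g=h+e^{2v}(\ell\theta+b)^2,\qquad h=\bar h+k,\qquad\int ve^{-f}=0,
\end{equation}
where $k,v,b$ are basic and $\ell>0$ is constant. We put $x=(k,v,b)$ and $z=(x,\ell)$. We use the
$C^{4,\alpha}$ norm $\|x\|$, and set $|z|=\|x\|+|\ell|$.

On basic symmetric $2$-tensors let
$$(Lk)_{ij}=\Delta_fk_{ij}+2R_{ipjq}k^{pq}.$$
This operator is self-adjoint. It preserves the splitting $k=k^++k^-$ into $J$-invariant and
$J$-anti-invariant parts, and it satisfies the standard identities
\begin{equation}\label{Lid}
L(Rc)=Rc,\qquad L(\Lie_W\bar h)=\Lie_{(\Delta_f+\frac12)W}\bar h .
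\end{equation}
See \cite{HM} for the use of the weighted Hodge Laplacian in the study of $L$.

\begin{lem}\label{spec}
(1) The largest eigenvalue of $L$ is $1$, and its eigenspace is $\R\,Rc$.

(2) On basic vector fields $\Delta_f+\frac12\le0$, and its kernel consists of real holomorphic fields.
\end{lem}
\begin{proof}
(1) We use $Rc$ as a barrier, as in \cite{Br}. Let $Lk=\lambda k$, $k\ne0$. After changing the sign of
$k$, there is $a>0$ such that $u=aRc-k$ is nonnegative and has a null vector $y$ at some point. There,
$$0\le(Lu)(y,y)=(1-\lambda)aRc(y,y),$$
so $\lambda\le1$. If $\lambda=1$, the positivity of the sectional curvature forces $u=0$ at this point.
Also $\Delta_f\tr u\le\tr u$ in this case. So $u\equiv0$ by the strong maximum principle.

(2) Since $\nabla f$ is holomorphic, $\Box=d\delta_f+\delta_fd$ preserves types and commutes with
$\bar\partial$. It equals $-\Delta_f+\frac12$ on $1$-forms and $-\Delta_f+1$ on $(0,2)$-forms. Let
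$W\ne0$ have eigenvalue $\lambda\ge0$, and let $\gamma$ be the $(0,1)$-part of its dual form. Then
$\Box\gamma=(1-\lambda)\gamma$. So $\bar\partial\gamma$ is parallel, hence zero. By (\ref{gysin}),
$\gamma=\bar\partial\phi$, where $\phi$ has weighted mean zero and $\Box\phi=(1-\lambda)\phi$. Futaki's
inequality (see \cite[\S5]{FOW}) states that
$\int|\bar\partial\phi|^2e^{-f}\ge\frac12\int|\phi|^2e^{-f}$, with equality only if $\bar\partial\phi$
is dual to a holomorphic field. Adding the inequalities for $\phi$ and $\bar\phi$ gives $\lambda=0$, and
equality holds in both.
\end{proof}

Let $U$ be the sum of the eigenspaces of $L$ with nonnegative eigenvalues. Put
$$U_1=\R\,Rc\oplus\{\Lie_W\bar h:(\Delta_f+\tfrac12)W=0\}\subset U,$$
and let $U_0$ be its orthogonal complement in $U$. Let $\Pi_0$ and $\Pi_1$ be the orthogonal projections
onto these finite-dimensional spaces. The modes in $U_1$ come from scaling and diffeomorphisms. We do not
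need to know whether $U_0$ vanishes, because the curvature condition controls it.

To see this, let $\mathfrak m\subset\Lambda^2\nu$ be the real part of $\Lambda^{2,0}\oplus\Lambda^{0,2}$,
which is the kernel of $Rm(\bar h)$. Let $\cK(k)$ be the first variation of the $(0,4)$ curvature tensor in
the direction $k$, restricted to a quadratic form on $\mathfrak m$. The curvature terms in the variation
formula vanish on $\mathfrak m$. So, up to a constant factor, $\cK(k)$ is the restriction of
\begin{equation}\label{K}
\nabla_i\nabla_pk_{jq}-\nabla_i\nabla_qk_{jp}-\nabla_j\nabla_pk_{iq}+\nabla_j\nabla_qk_{ip}.
\end{equation}

\begin{lem}\label{linear}
If $k\in C^{4,\alpha}$ and $\cK(k)=0$, then $\Pi_0k=0$.
\end{lem}
\begin{proof}
We first show that there are a constant $a$ and basic vector fields $W,W'$ such that
\begin{equation}\label{dec}
k=a\bar h+(\Lie_W\bar h)^++(\Lie_{W'}\bar h)^- .
\end{equation}
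The components of (\ref{K}) of type $(a,b,\bar c,\bar d)$ say that the $(1,1)$-form $k^+(J\cdot,\cdot)$
is $\partial\bar\partial$-closed. By K\"ahler Hodge theory and (\ref{gysin}), it equals
$a\omega+(d\gamma)^{1,1}$ for a real basic $1$-form $\gamma$. Defining $W$ by $\iota_W\omega=\gamma$, we
obtain the $J$-invariant part of (\ref{dec}).

For the other part, let $\cT=\nu^{1,0}$. We claim that the basic Dolbeault groups $H^1(\cT)$ and
$H^1(\Lambda^2\cT)$ vanish. Let $\mathcal O(c)$ be the transversely holomorphic line bundle whose basic
sections are the functions $\phi$ on $M$ with $\xi_w\phi=\sqrt{-1}c\phi$. It is positive for $c>0$. Since
$\rho>0$, the Bochner--Kodaira formula gives $H^q(\mathcal O(c))=0$ for $q\ge1$ and $c\ge0$. With
$\mathcal E=\bigoplus_j\mathcal O(w_j)$, the field $\sum w_jz_j\partial/\partial z_j$ defines the Euler
sequences
$$0\to\mathcal O\to\mathcal E\to\cT\to0,\qquad
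0\to\cT\to\Lambda^2\mathcal E\to\Lambda^2\cT\to0 .$$
They have smooth basic splittings, so they induce long exact sequences. The first gives $H^q(\cT)=0$ for
all $q\ge1$, and then the second gives $H^1(\Lambda^2\cT)=0$.

In this paragraph all indices are antiholomorphic. Put $E_{abc}=\nabla_ak_{bc}-\nabla_bk_{ac}$. By
(\ref{K}), $\nabla_dE_{abc}=\nabla_cE_{abd}$. So $E$ is $\bar\partial$-closed as a $\Lambda^2\cT$-valued
form in its last index. Hence $E_{abc}=\nabla_cD_{ab}$ with $D$ skew. For $\mu=k+D$ we find
$$\nabla_a\mu_{bc}-\nabla_b\mu_{ac}=E_{abc}+E_{bca}+E_{cab}=0 .$$
Since $H^1(\cT)=0$, we have $\mu_{bc}=\nabla_bZ_c$ for some $Z$. Thus
$2k_{bc}=\nabla_bZ_c+\nabla_cZ_b$, and (\ref{dec}) is proved.

Now let $k'\in U_0$ be an eigentensor, with eigenvalue $\lambda\ge0$, and let $W$ be an eigenfield of
$\Delta_f+\frac12$. If the eigenvalue of $W$ is not $\lambda$, then $k'\perp(\Lie_W\bar h)^\pm$ by
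(\ref{Lid}). If it is $\lambda$, then $\lambda=0$ and $W$ is holomorphic by Lemma \ref{spec}. In that case
$(\Lie_W\bar h)^-=0$ and $(\Lie_W\bar h)^+\in U_1$. By density, $k'\perp(\Lie_W\bar h)^\pm$ for every $W$.
Since $\bar h=2Rc+\Lie_{\nabla f}\bar h$, we also have $k'\perp\bar h$. So (\ref{dec}) gives $k'\perp k$.
\end{proof}

\begin{lem}\label{constraint}
If $|z|$ is small and the metric (\ref{ansatz}) has $Rm\ge0$, then
$\|\Pi_0k\|\le\frac14\|k\|+C|z|^2$.
\end{lem}
\begin{proof}
Put $F=\ell\rho+db$. On horizontal vectors $Rm(g)=Rm(h)+e^{2v}F*F$. Hence $\cK(k)\ge-C|z|^2$ pointwise.
By (\ref{K}), the trace of $\cK(k)$ is a divergence, so it has integral zero. Therefore
$\|\cK(k)\|_{L^1}\le C|z|^2$. On the other hand,
$$\|\Pi_0k\|\le\tfrac14\|k\|+C\|\cK(k)\|_{L^1}$$
for all $k$. Otherwise, a sequence of counterexamples of norm one would subconverge in $C^4$ to a tensor
contradicting Lemma \ref{linear}.
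\end{proof}

We now write down the Ricci flow in a gauge which damps the modes in $U_1$. Since
$2Rc=\bar h-\Lie_{\nabla f}\bar h$, there are a number $c(k)$ and a smooth basic field $W_1(k)$, both
linear in $\Pi_1k$, such that
$$c(k)\bar h+\Lie_{W_1(k)}\bar h=-2\Pi_1k .$$
In the following formulae, barred quantities refer to $\bar h$ and the others refer to $h$. Put
$$W=h^{ij}(\Gamma_{ij}-\bar\Gamma_{ij})-\nabla v-\bar\nabla f+W_1(k),\qquad
\chi=h^{ij}\bar\nabla_ib_j-b(\bar\nabla f).$$
With $F=\ell\rho+db$, $F^2_{ij}=h^{pq}F_{ip}F_{jq}$ and $|F|^2=\tr F^2$, consider the system
\begin{equation}\label{sys}
\begin{aligned}
\partial_sh&=-2Rc(h)+2\nabla^2v+2dv\otimes dv+e^{2v}F^2+\Lie_Wh+(1+c(k))h,\\
\partial_sv&=\Delta v+|\nabla v|^2-\tfrac14e^{2v}|F|^2+Wv-\kappa,\\
\partial_sb&=-\delta F+3\iota_{\nabla v}F+\iota_WF+d\chi
 +\big(\tfrac{1+c(k)}2+\kappa\big)b,\\
\partial_s\ell&=\big(\tfrac{1+c(k)}2+\kappa\big)\ell .
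\end{aligned}
\end{equation}
Here $\kappa=\kappa(z)$ is the number which keeps $\int ve^{-f}=0$. By the Kaluza--Klein formulae for the
Ricci tensor of (\ref{ansatz}), for $\ell>0$ this system says that
$$\partial_sg=-2Rc(g)+(1+c(k))g+\Lie_Zg,$$
where $Z$ is the horizontal lift of $W$ plus $\chi\xi/\ell$. Thus $\lambda(s)g(s)$ becomes a Ricci flow in
the time $t$, after diffeomorphisms preserving $\xi$, if
\begin{equation}\label{time}
\frac{d\lambda}{ds}=-(1+c(k))\lambda,\qquad \frac{dt}{ds}=\lambda .
\end{equation}
In particular the condition $Rm\ge0$ is preserved.

The system (\ref{sys}) is smooth across $\ell=0$, and $z=0$ is stationary. It is strictly parabolic in $x$,
with principal part $h^{ij}\bar\nabla_i\bar\nabla_j$. Because $\delta_f\rho=0$, its linearization at $0$ is
$$\partial_sx=Ax=\big((L-2\Pi_1)k,\ \Delta_fv,\ \Delta_fb\big),\qquad \partial_s\ell=\tfrac12\ell .$$
Recall that $v$ has mean zero and that there is no parallel $1$-form. So $A$ is negative on the orthogonal
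complement of $U_0$. By Lemma \ref{spec}, $\|e^{sA}\|\le Ce^{\mu s}$ for $s\geq0$, with some $\mu<1$. Fix
$S\ge2$ such that $\|(1-\Pi_0)e^{SA}\|\le\frac18$. By the implicit function theorem in parabolic H\"older
spaces, the solution exists on $[0,S]$ for small data and depends smoothly on them. The time-$S$ map has the
form
\begin{equation}\label{Phi}
\Phi(x,\ell)=\big(e^{SA}x+Q(z),\ \ell\,e^{S/2+q(z)}\big),
\end{equation}
where $Q$ and $q$ are smooth, $Q(0)=0$, $DQ(0)=0$ and $q(0)=0$.

\begin{thm}\label{dyn}
Up to translation in $s$, the system (\ref{sys}) has exactly one solution $z^*(s)$ near $s=-\infty$ such that
\begin{equation}\label{fast}
\ell>0,\qquad \ell\to0,\qquad\|x\|=O(\ell^2)\qquad\text{as }s\to-\infty .
\end{equation}
Its metrics have $Rm\ge0$. Suppose that $z_i\to0$ are smooth data with $\ell_i>0$ whose metrics have
$Rm\ge0$. Then there are $j_i\to\infty$ such that $\Phi^{j_i}(z_i)$ subconverges to a point of $z^*$, whose
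metric is not round.
\end{thm}
\begin{proof}
Let $z$ be small with $Rm\ge0$, and let $z'=\Phi(z)$. We estimate $(1-\Pi_0)x'$ by (\ref{Phi}), and
$\Pi_0x'$ by Lemma \ref{constraint}. This gives $\|x'\|\le\frac18\|x\|+\frac14\|x'\|+C|z|^2$. Hence, in a
fixed neighborhood of $0$,
$$\|x'\|\le\tfrac12\|x\|+C_0\ell^2,\qquad 2\ell\le\ell'\le C\ell .$$
Fix a small $\ell_*>0$, and let $j_i$ be the first index for which $\Phi^{j_i}(z_i)$ has $\ell\ge\ell_*$. By
induction, the iterates $\Phi^j(z_i)=(x,\ell)$ with $j\le j_i$ remain in this neighborhood and satisfy
$$\|x\|\le2^{-j}\|x_i\|+2C_0\ell^2 .$$
Clearly $j_i\to\infty$. Shift the time $j_iS$ to $0$. By parabolic regularity, the solutions subconverge
smoothly to a solution on $(-\infty,0]$ with $Rm\ge0$ which satisfies (\ref{fast}). Its metric at $s=0$ is
not round, because $\ell_*$ is small and so $Rc$ is almost degenerate along $\xi$.

Such data $z_i$ exist. Indeed, let $\eta$ be a connection for which $d\eta$ is a constant multiple of $\omega$.
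The metrics $\bar h+\ell^2\eta^2$ correspond to $x=(0,0,\ell(\eta-\theta))$. They have $Rm>0$ for small $\ell$,
by Lemma \ref{pos} and (\ref{berger}).

It remains to prove uniqueness. By (\ref{fast}), $(\log\ell)'=\frac12+O(\ell^2)$. So after a translation we have
$\ell=e^{s/2}(1+O(e^s))$ and $\|x\|=O(e^s)$. Take two such solutions $z,\tilde z$, and let
$d_j=|z(jS)-\tilde z(jS)|$. Then $D=\sup_{j\le j_0}e^{-jS}d_j$ is finite for $j_0\ll0$. Iterate (\ref{Phi}) from
$-\infty$. The initial terms disappear, because $\mu<1$ and $\ell/\tilde\ell\to1$. We get
\begin{align*}
\|x(jS)-\tilde x(jS)\|&\le C\sum_{i<j}e^{\mu(j-i)S}e^{iS/2}d_i,\\
|\ell(jS)-\tilde\ell(jS)|&\le Ce^{jS/2}\sum_{i<j}d_i .
\end{align*}
Hence $D\le Ce^{j_0S/2}D$, with $C$ independent of $j_0$. So $D=0$ for $j_0\ll0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Two further preparations are needed. They place a collapsed solution within the range of Theorem \ref{dyn}.
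Let $g(t)$, $t<T$, be a maximal solution on $S^{2m+1}$ satisfying (\ref{rf}) and (\ref{coll}). Let $\zeta$ be an
isometric flow with a transverse metric $h$ and a connection $\eta$. We say that $(\zeta,h)$ is
\emph{attainable} if there are $\zeta$-invariant metrics
$$h_i+e^{2v_i}(\ell_i\eta+b_i)^2,\qquad (h_i,v_i,b_i,\ell_i)\to(h,0,0,0)\ \text{ smoothly},$$
with $h_i,v_i,b_i$ basic and $\ell_i>0$, each of which is homothetic to some $g(t)$. This property does not depend
on $\eta$. It is preserved by diffeomorphisms, by rescaling $\zeta$ or $h$, and by smooth limits of $h$ with $\zeta$
fixed.

\begin{lem}\label{att}
There is an attainable pair $(\zeta,h)$ with $h$ positive.
\end{lem}
\begin{proof}
Take $\xi$ from Theorem \ref{killing} and $g_i$ from Theorem \ref{limit}. Write
$$g_i=h_i+e^{2v_i}N_i^2\theta_i^2,$$
where $\theta_i$ is a connection for $\xi$ and $N_i=\max|\xi|_{g_i}$. By Theorem \ref{killing}, $v_i$ and
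$N_id\theta_i$ tend to zero with all covariant derivatives. On transversals of uniform size in the lifted balls,
$h_i$ subconverges to the K\"ahler factor of the local limit.

By Hodge theory, $\theta_i=c_i\eta_i+a_i$. Here $a_i$ is basic and coclosed, $\eta_i$ is a connection for $c_i\xi$,
and $\omega_i=\frac12d\eta_i$ is harmonic. By (\ref{gysin}), $\omega_i\ne0$. We choose $c_i>0$ so that
$\max|\omega_i|$ is the norm of a K\"ahler form. Elliptic estimates on the transversals bound all derivatives of
$\omega_i$. Since $Rm(h_i)\ge-o(1)$, Bochner's formula shows that the average of $|\nabla\omega_i|^2$ tends to zero.
By the Bishop--Gromov inequality, every $g_i$-ball of a fixed radius carries a definite fraction of the volume. So
$\nabla\omega_i\to0$ uniformly. The transversals of the local limits have holonomy $U(m)$, and therefore $\omega_i$
subconverges on them to the K\"ahler form, up to sign.

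Now stretch the metric along $\xi$ by setting $\gamma_i=h_i+\varepsilon^2\eta_i^2$, where $\varepsilon>0$ is small and
fixed. By (\ref{berger}), $Rm(\gamma_i)\ge c>0$ for large $i$. The curvature of $\gamma_i$ is bounded with all its
derivatives, and Myers' theorem bounds the diameter. A simply connected closed manifold with finite $\pi_2$ and
sectional curvature in $[\delta,1]$ has injectivity radius at least $i(n,\delta)>0$ \cite{PT,FR}. So, modulo
diffeomorphisms, $(\gamma_i,c_i\xi)$ subconverges smoothly to a metric and a Killing field $\zeta$ of constant length
$\varepsilon$. By Lemma \ref{conj}, after changing $c_i$ by factors tending to one, we may assume that $c_i\xi=\zeta$.
Then $h_i\to h$ and $\eta_i\to\eta$ smoothly, and $h$ is positive.

Put $\ell_i=N_ic_i$. The harmonic part of $N_id\theta_i$ is $2\ell_i\omega_i$, so $\ell_i\to0$. The coclosed forms
$N_ia_i$ then satisfy $d(N_ia_i)\to0$ smoothly. Since $H_B^1=0$, they tend to zero smoothly. Hence
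$N_i\theta_i=\ell_i\eta+b_i$ with $b_i\to0$.
\end{proof}

\begin{lem}\label{attsol}
The pair $(\xi_w,h_w)$ is attainable for some $w$.
\end{lem}
\begin{proof}
Let $h(\tau)$ be the transverse Ricci flow starting from the metric $h$ of Lemma \ref{att}. Write the Ricci flow of
$\zeta$-invariant metrics as in (\ref{sys}), with $F=\ell\,d\eta+db$ and with $h(\tau)$ as the background metric,
omitting $f$, $W_1$, $\kappa$ and the rescaling terms. This system is strictly parabolic and smooth in the constant
$\ell$, and $(h(\tau),0,0,0)$ solves it. By continuous dependence on the data, each $(\zeta,h(\tau))$ is attainable.

By Theorem \ref{sol}, a sequence of the corresponding normalized Sasakian structures converges, modulo diffeomorphisms,
to that of some $(\xi_w,h_w)$. By Lemma \ref{conj} we may take all their Reeb fields to be constant multiples of $\xi_w$.
So the limit is attainable.
\end{proof}

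\textbf{Proof of Theorem \ref{main}.}
(1) Let $g_w(t)$ be the Ricci flow determined by the solution $z^*$ of Theorem \ref{dyn}. Along $z^*$ we have
$c(k)=O(e^s)$. So (\ref{time}) shows that $\lambda e^s$ has a positive limit and that $\lambda/|t|\to1$ as $s\to-\infty$.
The metrics of $z^*$ have bounded curvature, and their volumes tend to zero. Hence $g_w$ is ancient, of Type I and
collapsed. Its rescaled transverse metrics converge to $h_w$, and $|\xi|^2=\lambda\ell^2e^{2v}$ has a positive limit. The
holonomy group of any metric on $S^n$ is $SO(n)$, so $Rm>0$ by the strong maximum principle. All the choices in Section 5
can be made equivariant under $T^{m+1}$, and so $g_w$ is $T^{m+1}$-invariant. For equal weights the same holds for
$U(m+1)$, and we obtain the Berger metrics.

Permuting or rescaling $w$ does not affect the construction. Conversely, the second eigenvalue of $Rc$ is at least $c/|t|$
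for $t\ll0$. So the area spanned by any two independent tangent vectors tends to infinity as $t\to-\infty$. It follows that
the Killing fields of bounded length are tangent to $\xi_w$, hence are its constant multiples. Thus $g_w$ determines $\xi_w$
up to conjugation and a constant factor. The fixed set of $\exp(\tau\xi_w)$ is a sphere of dimension
$2\#\{j:\tau w_j\in2\pi\mathbb Z\}-1$. These dimensions determine the weights with their multiplicities, starting from the
largest. This proves (1).

(2) The de Rham decomposition is preserved by the flow \cite{K2}, and each factor again satisfies (\ref{rf}). So we may
assume that $M$ is irreducible and not flat.

Suppose first that the injectivity radius of $g(t_i)$ is at least $c\sqrt{|t_i|}$ for some sequence $t_i\to-\infty$. Then
Perelman's entropy $\mu(g(t_i),\tau)$ is bounded below uniformly for $|t_i|/2\le\tau\le2|t_i|$. By its monotonicity
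\cite{Pe}, the solution is $\kappa$-noncollapsed on all scales (compare \cite{CZ}). By \cite{LR} it is a symmetric space,
which must be compact.

If $M$ is noncompact, then its soul splits off isometrically, because $M$ is simply connected and $Rm\ge0$
\cite[Theorem 5.1]{CW}. So the soul is a point. Sharafutdinov's estimate \cite{Sh} then gives
$\operatorname{inj}\ge\pi/\sqrt{\sup\sec}\ge c\sqrt{|t|}$, and the previous paragraph excludes this case.

If $M$ is closed and not symmetric, it is diffeomorphic to a complex projective space, or it has $Rm>0$
\cite[Theorem 7.34]{CLN}. In the latter case it is diffeomorphic to a sphere \cite{BW}. If $|t|^{-n/2}\vol(g(t))$ does not
tend to zero, Cheeger's lemma gives the injectivity radius bound above. By the Chern--Gauss--Bonnet formula this always
happens when $n$ is even, since then $\chi(M)\ne0$. So the only remaining case is a solution on $S^{2m+1}$ with $Rm>0$
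which satisfies (\ref{coll}).

In this case Lemma \ref{attsol} gives weights $w$ and data $z_i\to0$ for (\ref{sys}) whose metrics are homothetic to time
slices of $g$. (The mean of $v_i$ is absorbed into $\ell_i$ and $b_i$.) By Theorem \ref{dyn} there are times $t_i^*<T$ such
that, after rescaling and diffeomorphisms, $g(t_i^*)$ converges to a time slice $g^*$ of $g_w$ which is not round.

No subsequence of $t_i^*$ tends to $-\infty$, since the scale-invariant quantity $\vol\cdot\max|Rm|^{n/2}$ tends to zero
there. No subsequence tends to $T$, since $g(t)$ becomes round there \cite{BW}. So a subsequence converges to some $t^*<T$,
and $g(t^*)$ is homothetic to $g^*$. By forward and backward uniqueness \cite{K1}, $g$ agrees with $g_w$ up to isometry,
parabolic rescaling and time translation. \hfill$\Box$

\end{document}
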